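\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}

\title{One-dimensional gradient ranges and the H\"older exponent $1/3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For all $n,m\ge2$ we construct nonzero compactly supported $C^1$ maps
$\R^n\to\R^m$ whose gradient range is an arc. For $n=2$ they can be taken
in $C^{1,\alpha}$ for any $\alpha<1/3$. This exponent is sharp: if
$\alpha>1/3$, every $C^{1,\alpha}$ map $\R^n\to\R^m$ whose gradient range
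has topological dimension one is a cylinder. The same threshold governs
surfaces in $\R^3$. A $C^{1,\alpha}$ function of two variables whose
gradient has Brouwer degree zero on every subdomain is developable if
$\alpha>1/3$, and need not be if $\alpha<1/3$.
\end{abstract}

{\small
\noindent\textbf{Mathematics Subject Classification (2020).}
Primary 26B05; Secondary 26B35, 53A05, 53C24.\par
\smallskip
\noindent\textbf{Keywords.}
Gradient ranges; bumps; developable surfaces; convex integration;
Brouwer degree.\par
}

\section{Introduction}

A \emph{bump} is a nonzero map $v:\R^n\to\R^m$ with compact support.
The \emph{gradient range} of a $C^1$ map $v$ is the set of matrices
\[
G_v=\{\nabla v(x):x\in\R^n\}\subset\R^{m\times n}.
\]
It is homeomorphic to the Gauss image of the graph of $v$, that is, to
the set of its tangent $n$-planes in the Grassmannian. How small can this
set be? For scalar bumps it is as large as its ambient space allows.
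Hu \cite{Hu} recently proved that it is the closure of its interior,
which answered a question of Borwein, Fabian, Kortezov, and Loewen
\cite{BFKL}. For a bump with $m\ge2$, some projection of $G_v$ to $\R^n$
therefore has interior points, and one might expect $G_v$ to have
topological dimension at least $n$.

At the other extreme are the \emph{cylinders}
\[
v(x)=Ax+g(\nu\cdot x),\qquad
A\in\R^{m\times n},\quad \nu\in\R^n,\quad g\in C^1(\R,\R^m).
\]
By the classical work of Hartman and Nirenberg \cite{HN}, an entire $C^2$
function whose Hessian has rank at most one is a cylinder. Below $C^2$,
the natural substitute for the rank is the topological (covering)
dimension $\dim G_v$.

\begin{problem}\label{prob}
Let $n,m\ge2$. Does every $C^1$ bump $v:\R^n\to\R^m$ satisfy
$\dim G_v\ge n$? How much regularity is needed for $\dim G_v\le1$ to
force a map $v:\R^n\to\R^m$ to be a cylinder?
\end{problem}

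For scalar functions of two variables, $C^1$ is enough. Call
$f\in C^1(\Omega)$, with $\Omega\subset\R^2$ open, \emph{developable} if
each $z\in\Omega$ either has a neighborhood on which $\nabla f$ is
constant, or lies on a line $\ell$ such that $\nabla f$ is constant on
the component of $\ell\cap\Omega$ containing $z$. Pogorelov \cite{Pog}
proved that $f$ is developable if $\nabla f(\Omega)$ has measure zero,
and Korobkov \cite{Kor07} showed that empty interior suffices; see
\cite[Section~2.1]{DLP} for this formulation. Korobkov \cite{Kor09} later
proved that gradient level sets are hyperplanes for $C^1$ maps in any
dimension and codimension whose gradient range is one-dimensional in a
suitable sense. As we recall these papers, that notion restricts the
planar projections of the range, while the note \cite{Kor10} treats
topological dimension one for scalar functions. We use neither of the
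last two results.

Our first theorem shows that for $m\ge2$ the topological hypothesis
alone gives no rigidity. An \emph{arc} is a set homeomorphic to $[0,1]$.

\begin{theorem}\label{thm:arc}
Let $n,m\ge2$ and $0<\alpha<1/(2n-1)$. Every smooth bump $\R^n\to\R^m$ is
a uniform limit of bumps $v\in C^{1,\alpha}(\R^n,\R^m)$ for which $G_v$
is an arc.
\end{theorem}

Thus the first question in Problem~\ref{prob} has a negative answer, in
the strongest possible form. For example, a plane in $\R^4$ can be
deformed on a compact set so that the tangent planes of the resulting
$C^1$ surface form an arc. The next theorem gives the exact H\"older
threshold in the second question. It does not depend on $n$ or $m$.

\begin{theorem}\label{thm:cylinder}
Let $n,m\ge2$. If $\alpha>1/3$, every
$v\in C^{1,\alpha}_{\mathrm{loc}}(\R^n,\R^m)$ with $\dim G_v\le1$ is a
cylinder. For every $\alpha<1/3$ this is false, even when $G_v$ is an arc.
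\end{theorem}

The rigidity comes from a statement about surfaces in $\R^3$. We say that
$f\in C^1(\Omega)$, $\Omega\subset\R^2$, has \emph{vanishing degrees} if
\[
\deg(\nabla f,U,p)=0
\quad\text{for all open }U\Subset\Omega
\text{ and all }p\notin\nabla f(\partial U).
\]
For $C^2$ functions this is equivalent to $\det\nabla^2f=0$, so it is a
topological way to say that the graph has zero Gauss curvature.

\begin{theorem}\label{thm:degree}
Let $\Omega\subset\R^2$ be open. If $\alpha>1/3$ and
$f\in C^{1,\alpha}_{\mathrm{loc}}(\Omega)$ has vanishing degrees, then
$\nabla f(\Omega)$ has measure zero and $f$ is developable. For every
$\alpha<1/3$ there is a bump $f\in C^{1,\alpha}(\R^2)$ with vanishing
degrees, and it has neither property.
\end{theorem}

This should be compared with the rigidity problem for $C^{1,\alpha}$
isometric immersions \cite{CDS}. For $\alpha>2/3$, very weak solutions of
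$\det\nabla^2f=0$ are developable by Lewicka and Pakzad \cite{LP}, and
flat surfaces in $\R^3$ are developable by De Lellis and Pakzad
\cite{DLP}. For $\alpha<1/3$, very weak solutions are flexible
\cite{CHI}. De Lellis and Pakzad point out that a general H\"older map
with zero local degrees can have an image of positive measure, which is
why their proof needs more than the degree of the Gauss map.
Theorem~\ref{thm:degree} shows that for gradients this obstacle
disappears above $1/3$ and is present below it. The theorem does not
lower the exponent $2/3$ in \cite{LP,DLP}, because that exponent is also
used there to show that the degrees vanish.

For bumps, the loss of regularity with growing $n$ in
Theorem~\ref{thm:arc} cannot be avoided.

\begin{proposition}\label{prop:upper}
Let $n\ge2$. If $v\in C^{1,\alpha}(\R^n,\R^m)$ is a bump and $G_v$ is an
arc, then $\alpha\le1/(n+1)$.
\end{proposition}

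So the exponent in Theorem~\ref{thm:arc} is sharp for $n=2$, and within a
factor of two for $n\ge3$. We do not close this gap, and we do not decide
the endpoint $\alpha=1/3$.

Theorem~\ref{thm:arc} is proved by Gromov's convex integration
\cite{Gromov}, one partial derivative at a time, with mollification as in
\cite{CDS}. The target set is built together with the map. It is a curve
that receives a finer coil at each step. Each coil has $m-1$ conserved
quantities, and these make the limit curve injective. Reaching the
exponent $1/3$ requires a separate length scale for each coordinate.
Rigidity rests on a Sard-type lemma: for $\alpha>1/3$, almost every level
set of a planar gradient is totally disconnected.

Section~\ref{sec:construction} constructs the arcs and proves
Theorem~\ref{thm:arc}. Section~\ref{sec:levels} studies level sets of
gradients and proves Theorems~\ref{thm:degree} and~\ref{thm:cylinder} and
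Proposition~\ref{prop:upper}.

Throughout, $0<\alpha\le1$, and $B_R$ is the open ball of radius $R$
about the origin. A \emph{continuum} is a compact connected set with more
than one point. The $i$th column of a matrix $A$ is $A^i$. Indices of
columns, of coordinates in $\R^n$, and of partial derivatives are read
modulo $n$. Bounds on derivatives of Lipschitz maps hold almost
everywhere.

\section{Coiled arcs and convex integration}\label{sec:construction}

Fix $n,m\ge2$. The shape of each coil is given by the smooth map
$c:\R^2\to\R^m$,
\[
c(\varphi,\theta)=
\bigl(\sin(\theta+\tau),\ \sin2(\theta+\tau),\ \dots,\
\sin((m-1)(\theta+\tau)),\ \tau\bigr),
\qquad \tau=\pi\sin2\pi\varphi .
\]
Only the first and last entries are present when $m=2$. The first lemma
says that the loop $c(\cdot,\theta)$ can be reparametrized to have any
small mean.

\begin{lemma}\label{lem:coil}
There are $\kappa>0$ and a smooth real function $H(y,\theta,b)$, defined
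for $y,\theta\in\R$ and $b\in\R^m$ with $|b|\le2\kappa$, such that
$H(0,\theta,b)=0$, $|H(y,\theta,b)-y|\le1$, each derivative of $H$ of
positive order is bounded, and
\[
\int_0^1c\bigl(H(y+t,\theta,b),\theta\bigr)\,dt=b .
\]
\end{lemma}

\begin{proof}
As functions of $\tau\in[-\pi,\pi]$, the entries of $c$ are linearly
independent and have mean zero. Hence $\xi\cdot c(\cdot,\theta)$ takes a
positive value for each $\xi\ne0$. By compactness there is $\kappa>0$
with $\max_\varphi\xi\cdot c(\varphi,\theta)\ge3\kappa|\xi|$ for all
$\xi,\theta$. For $|b|<3\kappa$, the function
\[
\xi\longmapsto\int_0^1\exp\bigl(\xi\cdot(c(\varphi,\theta)-b)\bigr)\,d\varphi
\]
thus tends to infinity with $|\xi|$, and its Hessian is positive
definite. Its minimizer $\xi$ depends smoothly on $(\theta,b)$. The
probability density on $[0,1]$ proportional to $\exp(\xi\cdot c)$ gives
$c$ the mean $b$. Extend this density periodically, and let
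$H(\cdot,\theta,b)$ be the inverse of its primitive vanishing at $0$.
A change of variables gives the integral formula. The map
$H(\cdot,\theta,b)$ is increasing and fixes the integers, and $H-y$ is
periodic in $y$ and $\theta$. This gives the bounds.
\end{proof}

The amplitude and frequency of the $k$th coil, and a small auxiliary
ratio, are
\[
r_k=\exp(-k^3),\qquad
\omega_k=\frac{k!}{r_kr_{k+1}\cdots r_{k+n-1}},\qquad
\rho_k=\frac{r_{k+n-1}}{r_{k-1}} .
\]
For each fixed integer $j$,
\begin{equation}\label{eq:ratios}
\frac{r_{k+j}}{r_k}=\exp\bigl(-3jk^2+O(k)\bigr),
\qquad
r_{k+n}\le\rho_kr_k\le\exp(O(k))\,r_{k+n}.
\end{equation}
Since $\omega_k=k\omega_{k-1}/\rho_k$ and $n\ge2$, we also have
\begin{equation}\label{eq:speeds}
r_k\omega_k=\frac{r_{k+n}\omega_{k+1}}{k+1},
\qquad
r_{k-n}\omega_{k-n}\le r_k\omega_{k-1}=\frac{\rho_kr_k\omega_k}{k}.
\end{equation}
The construction starts at a large index $k_0$. In this section,
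constants $C$ and the symbols $O$ and $o$, which refer to $k\to\infty$,
are uniform in $k_0\le k$ and in the matrix $A$ below.

Let $A\in[0,1]^{m\times n}$. Define smooth curves
$\gamma_k:\R\to\R^{m\times n}$ by $\gamma_k(s)=sA$ for $k<k_0$.
For $k\ge k_0$, obtain $\gamma_k$ from $\gamma_{k-1}$ by changing only
the $k$th column:
\begin{equation}\label{eq:curve}
\gamma_k^k(s)=\gamma_{k-1}^k(s)+r_k\,c\bigl(\omega_ks,\theta_k(s)\bigr),
\end{equation}
where $r_k\theta_k(s)$ is the last entry of $\gamma_{k-1}^k(s)$.
All these curves vanish at $s=0$, because $c(0,0)=0$. They converge
uniformly to a continuous curve $\gamma$, and
\begin{equation}\label{eq:tail}
|\gamma^{k+j}-\gamma_k^{k+j}|\le Cr_{k+j}\qquad(1\le j\le n).
\end{equation}

If $k_0$ is large, then for $k\ge k_0$ and $d=1,2$,
\begin{equation}\label{eq:slow}
|(\gamma_{k-1}^k)^{(d)}|\le\rho_kr_k\omega_k^d,
\qquad
|(\gamma_{k-1}^{k+j})'|=o(r_{k+j}\omega_k)\quad(1\le j\le n-1).
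\end{equation}
To see this, suppose that $|(\gamma_l^l)^{(d)}|\le Cr_l\omega_l^d$ for
$l<k$, as is true for $l<k_0$. For $0\le j\le n-1$ we have
$\gamma_{k-1}^{k+j}=\gamma_l^l$ with $l=k+j-n$, so \eqref{eq:slow}
follows from \eqref{eq:speeds} once $k_0\ge C$. In particular
$|\theta_k^{(d)}|\le\omega_k^d$. Then \eqref{eq:curve} gives the assumed
bound for $l=k$, with a constant depending only on $m$.

The matrix $A$ serves to put the curve in general position, in the manner
of \cite{SYC}. The following lemma is the only place where $m\ge2$ is
needed.

\begin{lemma}\label{lem:injective}
For almost every $A\in[0,1]^{m\times n}$, the curve $\gamma$ is injective
on $[-1,1]$.
\end{lemma}

\begin{proof}
Fix $\delta>0$, and suppose that $\gamma(s)=\gamma(t)$ with
$s,t\in[-1,1]$ and $|s-t|\ge2\delta$. For large $k$, let $s',t'$ be
points of $\omega_k^{-1}\Z$ nearest to $s,t$. Then $|s'-t'|\ge\delta$.
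Put
\[
\Delta=\gamma_{k-1}(s')-\gamma_{k-1}(t').
\]
By \eqref{eq:tail} and \eqref{eq:slow}, $|\Delta^{k+j}|\le Cr_{k+j}$ for
$0\le j\le n-1$.

The first $m-1$ entries of $\Delta^k$ are much smaller. Indeed, write
$\gamma_k^k=(z_1,\dots,z_m)$. By \eqref{eq:curve} and the form of $c$,
the $l$th entry of $\gamma_{k-1}^k$ equals
\[
z_l-r_k\sin(lz_m/r_k)\qquad(1\le l<m).
\]
This is a Lipschitz function of $z$ with constant at most $m$. By
\eqref{eq:tail}, $|\gamma_k^k(s)-\gamma_k^k(t)|\le Cr_{k+n}$. Together
with \eqref{eq:ratios} and \eqref{eq:slow}, this bounds those entries of
$\Delta^k$ by $C\rho_kr_k$. Thus $\Delta$ lies in a fixed box of volume
at most
\[
C\rho_k^{m-1}(r_k\cdots r_{k+n-1})^m\le C\rho_k\,(k!/\omega_k)^2 .
\]

Now fix $s',t'$ and regard $\Delta$ as a function of $A$. By
\eqref{eq:curve}, the last row of $\Delta-(s'-t')A$ does not depend on
$A$, and its other rows depend only on the last row of $A$. By Fubini's
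theorem, the set of $A$ for which $\Delta$ lies in the box has measure at
most $\delta^{-mn}$ times the volume of the box. There are at most
$C\omega_k^2$ pairs $(s',t')$. Hence the set of $A$ admitting $s,t$ as
above has outer measure at most $C\delta^{-mn}\rho_k(k!)^2$. This tends
to zero by \eqref{eq:ratios}. Finally, let $\delta\to0$ along a sequence.
\end{proof}

We next transfer Lemma~\ref{lem:coil} to the curve $\gamma_k$.

\begin{lemma}\label{lem:loops}
Let $k\ge k_0$, with $k_0$ large. There is a smooth real function
$\sigma(y,e,t)$, defined for $y\in\R$, $e\in\R^m$ with $|e|\le\kappa$,
and $t\in[0,1]$, such that $|\omega_k\sigma-y|\le2$, $\sigma(0,e,0)=0$,
and the map
\[
Y(y,e,t)=\frac{\gamma_k^k(\sigma(y,e,t))-\gamma_{k-1}^k(y/\omega_k)}{r_k}
\qquad\text{satisfies}\qquad\int_0^1Y(y,e,t)\,dt=e .
\]
The first derivatives of $\omega_k\sigma$ and the $C^2$ norm of $Y$ are
bounded by a constant depending only on $m$.
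\end{lemma}

\begin{proof}
Put $g(y)=\gamma_{k-1}^k(y/\omega_k)/r_k$, and let $\theta(y)$ be its last
entry. By \eqref{eq:slow}, $|g'|,|g''|\le\rho_k$. For $|b|\le2\kappa$ let
$h=H(y+t,\theta(y),b)$, so that $|h-y|\le2$. Then
\[
\frac{\gamma_k^k(h/\omega_k)}{r_k}-g(y)
=c(h,\theta(y))+\bigl[g(h)-g(y)\bigr]
+\bigl[c(h,\theta(h))-c(h,\theta(y))\bigr].
\]
Both brackets have $C^2$ norm $O(\rho_k)$ in $(y,b,t)$. By
Lemma~\ref{lem:coil}, the integral over $t$ is $b+E(y,b)$, where
$\|E\|_{C^2}=O(\rho_k)$. By the contraction principle and the implicit
function theorem, the equation $b+E(y,b)=e$ has a unique solution
$b(y,e)$ with $|b|\le2\kappa$. It is smooth, with uniformly bounded first
and second derivatives. Substitute it in $h$ and set $\sigma=h/\omega_k$.
\end{proof}

We now solve $\nabla v=\gamma\circ u$ for a map $v$ and a scalar function
$u$. Given $\alpha<1/(2n-1)$, fix $\eta>0$ with
\begin{equation}\label{eq:eta}
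\alpha(2n-1+2\eta)<1,\qquad\text{and put}\quad\beta=n-1+\eta .
\end{equation}
The size of $\partial_iu$ after step $k$ will be measured by
\[
L_{k,i}=r_k^{-\eta}\,r_l^{-\beta},
\qquad\text{where } k-n<l\le k \text{ and } l\equiv i \pmod n .
\]
These numbers increase with $k$, and $L_{k,i}\le L_{k,k}$. The frequency
used at step $k$ is $\lambda_k=\omega_kL_{k,k}$.

\begin{lemma}\label{lem:step}
Let $v_*$ be a smooth bump supported in $B_R$, $R\ge1$, and let $k_0$ be
sufficiently large. Put $v_{k_0-1}=r_{k_0+n}v_*$ and $u_{k_0-1}=0$. For
$k\ge k_0$ there are $C^{1,1}$ maps $v_k=v_{k-1}+w_k$ and Lipschitz
functions $u_k$, supported in $B_{R+1-1/k}$, such that for
$1\le i,j\le n$,
\begin{gather}
|\partial_{k+j}v_k-\gamma_k^{k+j}(u_k)|\le\frac{\kappa\,r_{k+j}}{j+1},
\label{eq:error}\\
|\partial_iu_k|\le C_0L_{k,i},\qquad
|\partial_i\partial_jw_k|\le C_0\,r_k\omega_k\frac{L_{k,i}L_{k,j}}{L_{k,k}},
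\label{eq:lip}\\
|u_k-u_{k-1}|\le3/\omega_k,\qquad |w_k|\le r_k^2,\qquad
|\nabla w_k|\le C_0r_k .\label{eq:increments}
\end{gather}
The constant $C_0$ depends only on $n$ and $m$.
\end{lemma}

\begin{proof}
For large $k_0$, estimate \eqref{eq:error} and the first estimate in
\eqref{eq:lip} hold at index $k_0-1$, and $|\nabla^2v_{k_0-1}|\le1$.
Suppose that the construction has been carried out below $k$. Set
\[
\varepsilon_k=(r_k/r_{k-1})^\eta,\qquad
\mu_i=\omega_kL_{k-1,i}/\varepsilon_k .
\]
Then $\omega_k\le\mu_i\le\omega_kL_{k,i}$, and
$\mu_{k+j}/\lambda_k=(r_k/r_{k+j-n})^\beta$ for $0\le j\le n-1$.
We have $\beta(n-j)>j$ for $1\le j\le n-1$, and $\beta n>n$. Therefore
\eqref{eq:ratios} gives
\begin{equation}\label{eq:small}
r_k\,\mu_{k+j}/\lambda_k=o(r_{k+j})\quad(1\le j\le n),
\qquad
\varepsilon_k\rho_kr_k=o(r_{k+n}).
\end{equation}

\emph{Mollification.}
We claim that
\begin{equation}\label{eq:column}
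|\partial_i\partial_kv_{k-1}|\le Cr_{k-n}\omega_{k-n}L_{k-1,i}
\le C\varepsilon_k\rho_kr_k\,\mu_i .
\end{equation}
By \eqref{eq:lip}, the contribution of $w_l$ is at most
$C_0r_l\omega_l(L_{l,k}/L_{l,l})L_{k-1,i}$. The terms with $l\le k-n$
have an admissible sum, because $r_l\omega_l$ at least doubles at each
step. If $l=k-n+j$ with $1\le j\le n-1$, then
\[
\frac{r_l\omega_l}{r_{k-n}\omega_{k-n}}\cdot\frac{L_{l,k}}{L_{l,l}}
=\exp\bigl(3(n-1)jk^2-3\beta jk^2+O(k)\bigr)\le1 .
\]
This proves the first inequality in \eqref{eq:column}. The second follows
from \eqref{eq:speeds}.

Convolve $\omega_ku_{k-1}$ and $\partial_kv_{k-1}$ with a product
mollifier of width $1/\mu_i$ in the $i$th coordinate. Call the results
$y$ and $T$, and put
\[
e=\frac{T-\gamma_{k-1}^k(y/\omega_k)}{r_k}.
\]
If a function satisfies $|\partial_i\phi|\le a\mu_i$ for all $i$, then
its mollification differs from it by at most $Ca$, and has first and
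second derivatives bounded by $a\mu_i$ and $Ca\mu_i\mu_j$. By
\eqref{eq:lip} and \eqref{eq:column}, this applies to $y$ with
$a=C_0\varepsilon_k$ and to $T$ with $a=C\varepsilon_k\rho_kr_k$. Using
\eqref{eq:slow}, \eqref{eq:small}, and \eqref{eq:error} at index $k-1$,
we obtain, for large $k_0$,
\begin{equation}\label{eq:mollified}
\begin{gathered}
|y-\omega_ku_{k-1}|\le1,\qquad
|T-\partial_kv_{k-1}|=o(r_{k+n}),\qquad |e|\le\kappa,\\
|\partial_i(y,e)|\le\mu_i,\qquad
|\partial_i\partial_j(y,e)|\le\mu_i\mu_j .
\end{gathered}
\end{equation}
The factor $\varepsilon_k$ has absorbed $C_0$. For the rest of the proof,
the constants $C$ depend only on $n$ and $m$.

\emph{Oscillation.}
Choose a smooth $\chi:\R^n\to[0,1]$, supported in $B_{R+1-1/k}$ and equal
to one near the supports of $y$ and $e$, with $\|\chi\|_{C^2}\le Ck^4$.
To keep the support compact, we switch off the oscillations one at a
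time. Let $N=\lceil kr_k/r_{k+n}\rceil=\exp(O(k^2))$. Fix a smooth
$\zeta:\R\to[0,1]$ equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. Define $\Lambda(x,t)$ to be $N$-periodic in $t$, with
\[
\Lambda(x,t)=2\,\zeta\bigl(N\chi(x)-l\bigr)\dist(t,\Z)
\qquad(l\le t\le l+1,\quad l=0,\dots,N-1).
\]
With $\sigma$ and $Y$ from Lemma~\ref{lem:loops}, put
\[
F(x,t)=Y\bigl(y(x),e(x),\Lambda(x,t)\bigr),\qquad
W(x,t)=\int_0^t\bigl(F(x,t')-\overline F(x)\bigr)\,dt',
\]
where $\overline F(x)$ is the mean of $F(x,\cdot)$ over a period. Define
\[
w_k(x)=\frac{r_k}{\lambda_k}W(x,\lambda_kx_k),\qquad
u_k(x)=\sigma\bigl(y(x),e(x),\Lambda(x,\lambda_kx_k)\bigr).
\]
Both vanish where $\chi=0$, since $\sigma(0,0,0)=0$ and $Y(0,0,0)=0$.

On a unit interval, $2\dist(t,\Z)$ is uniformly distributed in $[0,1]$.
Hence $\overline F=e$ where $\chi=1$. Where $\chi<1$ we have $y=0$ and
$e=0$. There $F$ has integral zero over each interval $[l,l+1]$ for which
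$\zeta(N\chi-l)\in\{0,1\}$, and at most one interval in a period is not
of this kind. So everywhere
\begin{equation}\label{eq:mean}
r_k|\overline F-e|\le Cr_k/N=o(r_{k+n}).
\end{equation}

Near the supports of $y$ and $e$, the function $\Lambda$ is independent
of $x$ and $W$ is $1$-periodic in $t$. Off these supports, the first and
second $x$-derivatives of $\Lambda$, $F$, and $W$ are at most
$\exp(O(k^2))$, which is smaller than every $\mu_i$. In both regions,
\eqref{eq:mollified} therefore gives
\[
|W|\le CN,\quad |W_t|+|W_{tt}|\le C,\quad
|W_{x_i}|+|W_{tx_i}|+|\Lambda_{x_i}|\le C\mu_i,\quad
|W_{x_ix_j}|\le C\mu_i\mu_j .
\]
Since $\mu_i\le\omega_kL_{k,i}$ and $\lambda_k=\omega_kL_{k,k}$, the
chain rule yields \eqref{eq:lip} and $|\nabla w_k|\le C_0r_k$. This fixes
$C_0$. Also $|w_k|\le CNr_k/\omega_k\le r_k^2$, and
$|\omega_ku_k-y|\le2$ gives $|u_k-u_{k-1}|\le3/\omega_k$. Thus
\eqref{eq:increments} holds.

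\emph{The new errors.}
By \eqref{eq:small}, \eqref{eq:mollified}, and \eqref{eq:mean},
\[
\partial_kv_k
=T+r_kF(x,\lambda_kx_k)-r_ke+o(r_{k+n})
=\gamma_k^k(u_k)+o(r_{k+n}).
\]
This gives \eqref{eq:error} for $j=n$. Let $1\le j\le n-1$. Then
$|\partial_{k+j}w_k|=o(r_{k+j})$ by \eqref{eq:small}. Moreover
$\gamma_k^{k+j}=\gamma_{k-1}^{k+j}$, so \eqref{eq:slow} and
\eqref{eq:increments} give
\[
|\gamma_k^{k+j}(u_k)-\gamma_{k-1}^{k+j}(u_{k-1})|=o(r_{k+j}).
\]
The previous error in this column was at most $\kappa r_{k+j}/(j+2)$.
Hence \eqref{eq:error} holds when $k_0$ is large.
\end{proof}

Theorem~\ref{thm:arc} follows by passing to the limit.

\begin{proof}
Let $v_*$ be a smooth bump. Take $k_0$ large, choose $A$ as in
Lemma~\ref{lem:injective}, and apply Lemma~\ref{lem:step}. We have
$|\nabla w_k|\le Cr_k$ and $|\nabla^2w_k|\le Cr_k\lambda_k$. By
interpolation,
\[
\|\nabla w_k\|_{C^{0,\alpha}}\le Cr_k\lambda_k^\alpha
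=\exp\bigl(-k^3+\alpha(2n-1+2\eta)k^3+O(k^2)\bigr).
\]
This is summable by \eqref{eq:eta}. So $v_k$ converges in $C^{1,\alpha}$
to a compactly supported map $v$. By \eqref{eq:increments}, $u_k$
converges uniformly to a compactly supported continuous function $u$ with
$|u|\le1$. By \eqref{eq:error},
\[
\nabla v=\gamma\circ u .
\]
Furthermore, $|v/r_{k_0+n}-v_*|\le2r_{k_0}^2/r_{k_0+n}$, which tends to
zero as $k_0\to\infty$. For large $k_0$ the map $v$ is thus a bump, so
$u$ is not constant. The set $u(\R^n)$ is then a nondegenerate compact
interval on which $\gamma$ is injective. Hence $G_v$ is an arc, and
$v/r_{k_0+n}$ is the required approximation.
\end{proof}

\section{Level sets of the gradient}\label{sec:levels}

The first assertion of the next lemma is a Sard-type covering estimate;
compare \cite{KK}. Some hypothesis beyond $C^1$ is needed for it, since
Buczolich \cite{Buc} constructed a $C^1$ function of two variables whose
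set of tangent planes has interior points in $\R^3$. The second assertion
uses the fact that disjoint continua crossing a rectangle are ordered.
The auxiliary map $h$ is needed only for Proposition~\ref{prop:upper}.

\begin{lemma}\label{lem:sard}
Let $\Omega\subset\R^2$ be open, $d\ge0$, and $\alpha>1/(d+3)$. Let
$f\in C^{1,\alpha}_{\mathrm{loc}}(\Omega)$ and
$h\in C^{0,\alpha}_{\mathrm{loc}}(\Omega,\R^d)$. For almost every
$(p,q)\in\R^2\times\R^d$, the set
\[
Z_{p,q}=\{x\in\Omega:\nabla f(x)=p,\ h(x)=q\}
\]
has the following properties:
\begin{enumerate}
\item[(i)] its image under $x\mapsto f(x)-p\cdot x$ has measure zero;
\item[(ii)] it contains no continuum.
\end{enumerate}
\end{lemma}

\begin{proof}
Divide a closed square in $\Omega$ into $N^2$ equal squares. Let $x$ lie
in the small square with centre $x_0$, and put
$(p,q,t)=(\nabla f(x),h(x),f(x)-x\cdot\nabla f(x))$. Then
\[
|p-\nabla f(x_0)|+|q-h(x_0)|\le CN^{-\alpha},\qquad
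|t+p\cdot x_0-f(x_0)|\le CN^{-1-\alpha}.
\]
These inequalities define a subset of $\R^{d+3}$ of measure at most
$CN^{-1-(d+3)\alpha}$. The union over all small squares has measure at
most $CN^{1-(d+3)\alpha}$, which tends to zero. So the set of all triples
$(p,q,t)$ is null, and Fubini's theorem gives (i).

Suppose that (i) holds at $(p,q)$ and (ii) fails. Then $Z_{p,q}$ contains
arbitrarily small continua. Cutting a small one by a vertical or
horizontal strip, we find a closed rectangle $Q\subset\Omega$, with
rational vertices and sides parallel to the axes, and a continuum
$K\subset Z_{p,q}\cap Q$ that meets two opposite sides of $Q$. By (i),
$f(x)-p\cdot x$ is constant on $K$. There are countably many rectangles.
So it suffices to fix $Q$ and, say, its vertical sides, and to show that
the set $E$ of pairs $(p,q)$ admitting such a continuum is null.

For each $(p,q)\in E$ choose $K$, a point $a\in K$ on the left side, and
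a point $b\in K$ on the right side. Thus
\begin{equation}\label{eq:chord}
f(b)-f(a)=p\cdot(b-a).
\end{equation}
Partition each vertical side into $N$ equal intervals, numbered upwards.
Assign to $(p,q)$ the indices $(i,j)$ of the intervals containing $a$ and
$b$. Different elements of $E$ have disjoint continua, and disjoint
continua in $Q$ cannot join interlaced pairs of boundary points. Hence no
two assigned pairs satisfy $i<i'$ and $j>j'$. It follows that at most
$2N-1$ pairs occur.

Fix $(p,q)\in E$, and let $(p',q')\in E$, with points $a',b'$, have the
same indices. Then $|p'-p|+|q'-q|\le CN^{-\alpha}$. Taylor's formula at
$a'$ and $b'$, together with \eqref{eq:chord} for $(p',q')$, gives
$f(b)-f(a)=p'\cdot(b-a)+O(N^{-1-\alpha})$. Therefore
\[
|(p'-p)\cdot(b-a)|\le CN^{-1-\alpha}.
\]
Since $|b-a|$ is at least the width of $Q$, all such $(p',q')$ lie in a
set of measure at most $CN^{-1-(d+2)\alpha}$. So $E$ has outer measure at
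most $CN^{-(d+2)\alpha}$ for every $N$.
\end{proof}

The next lemma needs only $C^1$ regularity. For $f\in C^1(\Omega)$, call
$p\in\R^2$ \emph{good} if $Z_p=\{\nabla f=p\}$ satisfies (i) and (ii).
The proof tilts a tangent plane in all directions, in the spirit of
Pogorelov's study of the points of a $C^1$ surface \cite{Pog}.

\begin{lemma}\label{lem:empty}
Let $\Omega\subset\R^2$ be an open disc, and let $f\in C^1(\Omega)$ have
vanishing degrees. If the good vectors are dense in $\R^2$, then
$Z_p=\varnothing$ for every good $p$.
\end{lemma}

\begin{proof}
Let $g$ be the difference of $f$ and an affine function. A regular level
set of $g$ contains no Jordan curve. Indeed, $\nabla g$ would be a
nonvanishing normal field along that curve, and would have degree one on
its interior. It follows that
\begin{equation}\label{eq:max}
\min_{\partial U}g\le g\le\max_{\partial U}g
\quad\text{on every nonempty open }U\Subset\Omega .
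\end{equation}
For if the second inequality failed, it would still fail after a small
change making the slope of the affine function good. By (i), there would
be a regular value $t$ with $\max_{\partial U}g<t<\max_{\overline U}g$.
Then $U\cap\{g=t\}$ would be a nonempty compact $C^1$ curve without
boundary, which we have excluded. The first inequality is proved in the
same way.

Now let $p$ be good, and suppose that $z\in Z_p$. Put
$g(x)=f(x)-f(z)-p\cdot(x-z)$. We first find a neighborhood of $z$ on
whose boundary $g$ changes sign only twice.

The set $Z_p$ is locally compact and contains no continuum, so it is
zero-dimensional. Hence $z$ lies in a polygonal Jordan domain
$U\Subset\Omega$ with $\partial U\cap Z_p=\varnothing$. Near
$\partial U$, the set $\{g=0\}$ is a $C^1$ curve. By the one-dimensional
Sard theorem, after a small translation of $U$ this curve avoids the
vertices and meets the sides transversally. By (i), we can choose a small
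$t>0$ such that $\pm t$ are regular values of $g$ and
$\partial U\cap\{|g|\le t\}$ is a finite union of disjoint segments,
along each of which $g$ runs from $-t$ to $t$ with nonzero derivative.

The set $\overline U\cap\{|g|\le t\}$ is a compact surface with corners.
Let $V$ be the interior of its component containing $z$. No boundary
curve of $V$ is a closed level curve, so each one contains a segment of
$\partial U$. The exterior of $U$ is connected, so there is only one
boundary curve. It consists of $2k$ segments of $\partial U$, for some
$k\ge1$, separated by arcs on which alternately $g=t$ and $g=-t$.

Traverse $\partial V$ counterclockwise. The vector $\nabla g$ points
along the outer normal where $g=t$, has negative tangential component on
the next segment, points along the inner normal where $g=-t$, and has
positive tangential component on the segment after that. Relative to the
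outer normal it thus makes $k$ clockwise turns, and so
\[
0=\deg(\nabla f,V,p)=1-k .
\]
Hence $\partial V$ consists of an arc on which $g=t$, an arc on which
$g=-t$, and two segments. Fix a point $z_+$ on the first arc.

For $\theta\in\R$ put $e_\theta=(\cos\theta,\sin\theta)$ and
\[
g_\theta(x)=g(x)+\varepsilon\,e_\theta\cdot(x-z).
\]
Choose $\varepsilon>0$ so small that, for every $\theta$, the set
$\partial V\cap\{g_\theta>0\}$ is connected and contains $z_+$. We have
$g_\theta(z)=0$ and $\nabla g_\theta(z)=\varepsilon e_\theta$. By
\eqref{eq:max}, every component of $\overline V\cap\{g_\theta>0\}$ or of
$\overline V\cap\{g_\theta<0\}$ meets $\partial V$. So there is a path in
$\overline V$ from $z$ to $z_+$ that begins with a segment in the
direction $e_\theta$ and satisfies $g_\theta>0$ after its initial point.
Let $\Theta(\theta)$ be the total change of $\arg(x-z)$ along this path.

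The number $\Theta(\theta)$ does not depend on the path. Two such paths,
with a common initial segment removed, form a loop in
$\overline V\cap\{g_\theta>0\}$. There is also a path from $z$ to
$\partial V$ on which $g_\theta<0$ after the initial point. It connects
$z$ to the exterior of $V$ without meeting the loop. So the loop has
winding number zero about $z$. In particular, $\Theta$ is
$2\pi$-periodic.

Fix $\theta$, a path for $\theta$, and a small $s>0$. For $\theta'$ near
$\theta$, we obtain a path for $\theta'$ by going straight from $z$ to
$z+se_{\theta'}$, following the short circular arc to $z+se_\theta$, and
continuing along the old path. Hence
$\Theta(\theta')=\Theta(\theta)+\theta-\theta'$. The function
$\Theta(\theta)+\theta$ is therefore constant on $\R$, which contradicts
the periodicity of $\Theta$.
\end{proof}

The two lemmas combine to give Theorem~\ref{thm:degree}.

\begin{proof}
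Let $\alpha>1/3$. On each disc in $\Omega$, almost every $p$ is good, by
Lemma~\ref{lem:sard} with $d=0$. By Lemma~\ref{lem:empty}, no good $p$ is
a value of $\nabla f$ on that disc. So $\nabla f(\Omega)$ has measure
zero, and $f$ is developable by the theorem of Pogorelov and Korobkov
stated in the introduction.

For the counterexample we use the following fact
\cite[Theorem~VI.1]{HW}. If $X$ is a compact metric space with
$\dim X\le1$ and $p\in\R^2$, then every continuous map $X\to\R^2$ is a
uniform limit of continuous maps omitting $p$. The degree is stable under
uniform approximation. Consequently,
\begin{equation}\label{eq:factor}
\begin{gathered}
\text{$f$ has vanishing degrees whenever $\nabla f$ factors continuously}\\
\text{through a separable metric space of dimension at most one.}
\end{gathered}
\end{equation}
For $\alpha<1/3$, let $f$ be a nonzero component of a bump given by
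Theorem~\ref{thm:arc} with $n=m=2$. It has vanishing degrees by
\eqref{eq:factor}. The set $G_f$ has interior points \cite{Hu}. If $f$
were developable, $\nabla f$ would vanish on each line on which it is
constant, and would be locally constant off these lines. Then $f$ would
be zero, a contradiction.
\end{proof}

We deduce Theorem~\ref{thm:cylinder} by restricting to planes.

\begin{proof}
Let $\alpha>1/3$ and $\dim G_v\le1$. Fix $\xi\in\R^m$ and put
$f=\xi\cdot v$. For each affine two-plane $P\subset\R^n$, the gradient of
$f|_P$ factors through $G_v$. By \eqref{eq:factor} and
Theorem~\ref{thm:degree}, $f|_P$ is developable.

We claim that the derivative of $f$ in some direction of $P$ is constant
on $P$. We may assume that $f|_P$ is not affine. Then each value of
$\nabla(f|_P)$ is taken at a boundary point of its level set, and hence
on a whole line. Lines carrying different values are disjoint. Since at
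least two values occur, all lines on which $\nabla(f|_P)$ is constant
have one direction $e$. On any other line with direction $e$, the
gradient is locally constant and therefore constant too. Thus
$f(x+te)-f(x)$ does not depend on $x\in P$, which proves the claim.

Next we show that $f$ is a cylinder. If $f$ is not affine, choose
Euclidean coordinates in which $g(t)=f(te_1)$ is not affine. For a
nonzero $w\perp e_1$, apply the claim to the plane spanned by $e_1$ and
$w$. The direction obtained is not parallel to $e_1$, so we can write it
as $w-a(w)e_1$. If $b(w)$ is the derivative of $f$ along this vector,
then
\[
f(te_1+sw)=g\bigl(t+sa(w)\bigr)+sb(w)\qquad(s,t\in\R).
\]
Differentiating at $s=0$ gives $\nabla f(te_1)\cdot w=g'(t)a(w)+b(w)$.
Since $g'$ takes two different values, $a$ and $b$ are linear. Taking
$s=1$ shows that $f$ is a cylinder. In particular, $G_f$ lies in a line.

Each component of $v$ is therefore a cylinder. If two non-affine
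components had nonparallel vectors $\nu$, the gradient range of their sum
would contain a parallelogram, and so would not lie in a line. Hence one
vector $\nu$ serves for all components, and $v$ is a cylinder.

For $\alpha<1/3$, take a bump $\R^2\to\R^m$ from Theorem~\ref{thm:arc}
and regard it as a map on $\R^n$ that depends only on $(x_1,x_2)$. Its
gradient range is an arc. It is not a cylinder, because a compactly
supported cylinder on $\R^2$ is zero.
\end{proof}

It remains to prove Proposition~\ref{prop:upper}.

\begin{proof}
Write $\nabla v=\gamma\circ u$, where $\gamma:[0,1]\to G_v$ is a
homeomorphism and $u:\R^n\to[0,1]$ is continuous and onto. Choose a
two-plane $P$ containing a point where $u=0$ and a point where $u=1$. For
$0<s<1$, the closed set $P\cap\{u=s\}$ separates $P$. It is therefore not
zero-dimensional \cite[Theorem~IV.4]{HW}, and so it contains a continuum.

Let $f$ be a nonzero component of $v$. By the previous paragraph, all but
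at most two elements of $G_f$ are taken by $\nabla f$ on some continuum
in $P$. On $P$ write $\nabla f=(\nabla(f|_P),h)$, where $h$ consists of
the $n-2$ normal derivatives. If $\alpha>1/(n+1)$, then
Lemma~\ref{lem:sard} with $d=n-2$ shows that $G_f$ has measure zero in
$\R^n$. This is impossible, because the gradient range of a scalar bump
has interior points \cite{Hu}.
\end{proof}

\end{document}
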